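\documentclass[twoside,12pt]{amsart}
\usepackage{fullpage,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cr}{cr}
\DeclareMathOperator{\id}{id}
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{document}

\title{Rigidity of $C^2$ critical circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the threshold of smoothness for the rigidity of critical circle
maps of bounded type. For $C^2$ maps, with any number of critical points of
arbitrary real orders, a conjugacy that matches the critical points and their
orders is absolutely continuous, but it need not be Lipschitz. For $C^{2+\nu}$
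maps with one critical point of odd order it is $C^{1+\alpha}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Numerical experiments of the early eighties suggested that the fine geometry
of a circle homeomorphism with a critical point is determined by its rotation
number and by the order of that point. For odd orders this is now a theorem,
provided the map is smooth enough. For infinitely renormalizable unimodal maps
of bounded type, de Melo and Pinto \cite{MP} showed that two derivatives
suffice. Guarino, Martens and de Melo \cite{GMM} pointed out that their
argument meets an obstacle on the circle, where the intervals of each level of
renormalization have total length one. They left open whether rigidity holds
below $C^3$, for instance in $C^{2+\nu}$, even for bounded type. We answer this
question, and we show that something different happens in $C^2$.

We identify orientation preserving circle homeomorphisms with their lifts to
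$\R$. For real $\ell>1$, let $p_\ell(x)=x|x|^{\ell-1}$. A \emph{model} is a
circle homeomorphism $P$ with a finite, nonempty set of critical points
$\zeta$, near each of which $P(x)=\zeta+p_{\ell(\zeta)}(x-\zeta)$, and which is
$C^\infty$ with positive derivative elsewhere. A \emph{$C^r$ critical circle
map} is a composition $f=A\circ P\circ B$, where $P$ is a model and $A$, $B$
are $C^r$ circle diffeomorphisms. The numbers $\ell(\zeta)$ are the
\emph{orders} of its critical points. The map is of \emph{bounded type} if its
rotation number is irrational with bounded partial quotients. A conjugacy
between two such maps is \emph{admissible} if it preserves orientation and
matches their critical points, respecting the orders. For maps with one
critical point there is exactly one admissible conjugacy as soon as the orders
and the irrational rotation numbers agree \cite{Yo}.

\begin{theorem}\label{ac}
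Let $h$ be an admissible conjugacy between two $C^2$ critical circle maps of
bounded type. Then $h$ and $h^{-1}$ are absolutely continuous, and
$\int_0^1(h'-1)\log h'<\infty$.
\end{theorem}

The unimodal theorem of \cite{MP} would suggest a smooth conjugacy. This is
false.

\begin{theorem}\label{notlip}
Let $f=A\circ P\circ B$ be a $C^\infty$ critical circle map of bounded type.
There are diffeomorphisms $\tilde A$, arbitrarily $C^2$ close to $A$, such that
$f$ and $\tilde A\circ P\circ B$ have an admissible conjugacy which is not
Lipschitz.
\end{theorem}

When there is one critical point, these two maps are therefore not $C^1$
conjugate. Any H\"older condition on the second derivative restores smooth
rigidity.

\begin{theorem}\label{smooth}
Let $\nu>0$, and let $f$ and $g$ be $C^{2+\nu}$ critical circle maps with one
critical point, of the same odd integer order, and with the same rotation
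number of bounded type. Then their admissible conjugacy is a $C^{1+\alpha}$
diffeomorphism for some $\alpha>0$.
\end{theorem}

The conclusion of Theorem \ref{smooth} was obtained for analytic maps by de
Faria and de Melo \cite{FM1,FM2}, and for $C^3$ maps by Guarino and de Melo
\cite{GM}. Arbitrary irrational rotation numbers are treated in \cite{KY,KT}
for analytic maps and in \cite{GMM} for $C^4$ maps. Gorbovickis and Yampolsky
proved rigidity theorems for orders close to an odd integer \cite{GY1}, and for
$C^3$ maps with two cubic critical points \cite{GY2}. For general orders and
any number of critical points, Estevez and de Faria \cite{EF} proved that
admissible conjugacies between $C^3$ maps are quasisymmetric, a property which
does not exclude that they are singular. Theorem \ref{ac} is the counterpart,
in the presence of critical points, of the theorem of Katznelson and Ornstein
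\cite{KO} on diffeomorphisms. For Herman's question on the $C^1$ linearization
of $C^2$ diffeomorphisms, which corresponds to Theorem \ref{notlip}, see Li and
Wang \cite{LW}.

The central idea of \cite{MP} is to shadow a deep renormalization of a smooth
map by an analytic map with exactly the same combinatorics. The main lemma in
the proof of Theorem \ref{smooth} does this for circle maps. In it, $R^mf$ is
the $m$-th renormalization of $f$, viewed as a circle map by means of a chart
(see Section \ref{analytic}).

\begin{lemma}\label{shadow}
Let $f$ be as in Theorem \ref{smooth}. There are constants $C$ and $\lambda<1$,
and a compact set $\cK$ of analytic critical circle maps, with the following
property: for every large $m$, and for a suitable chart with nonlinearity at
most $C$, some $F_m\in\cK$ has the same rotation number as $R^mf$ and
\[
\|R^mf-F_m\|_{C^0}\le C\lambda^m .
\]
\end{lemma}

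Theorem \ref{smooth} then follows by the splitting of time used in \cite{MP}.
We renormalize $m$ times, pass to the analytic shadows, and renormalize a
further number of times equal to a small fraction of $m$. The shadows have time
to converge to each other, but not to separate from the maps they shadow.

For $C^2$ maps the error in the shadowing has no rate, and Theorem \ref{ac}
needs another kind of shadow. We construct smooth maps $k$, converging to $h$,
such that $k\circ f\circ k^{-1}$ coincides with $g$ outside small neighborhoods
of the critical points. To each $k$ we attach an energy $E(k)$, which is
invariant under M\"obius maps, and a square function $N(k)$, which controls
$\int\log k'$. Conjugating $k$ by a power map \emph{increases} the energy, by
at least a multiple of a Dirichlet integral $\cD$ (Proposition \ref{power}).
Composing with $C^2$ diffeomorphisms changes it by at most $C(1+N)$. Since $k$
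is almost a conjugacy, these two changes nearly cancel, and so
$\cD\le C(1+N)$. On the other hand, the dynamics carries every small interval
to the vicinity of a critical point, and this gives $N^2\le C(1+\cD)$. Hence
$N$ is bounded.

The energy is the integral of the logarithm of the distortion of the Liouville
measure. It was suggested by Bonahon's intersection number of Liouville
currents \cite{Bo}, and related cocycles appear in \cite{Na,MY}. The use of
square summability over the scales goes back to \cite{Ca,KO}. Theorem
\ref{notlip} is proved by successive conjugations, as in \cite{AK}, with a
truncation in the spirit of \cite{LKK}.

\section{Shadowing critical circle maps}

Two models with the same cyclic list of orders differ by smooth changes of
coordinates in the source and in the target. Conjugating by $B$, we may
therefore assume that our maps are \emph{normalized}:
\[
f=A_1\circ P,\qquad g=A_2\circ P,\qquad h\circ f=g\circ h,
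\]
where $h$ fixes the critical points of $P$. The letters $C$, $c$, $\gamma$ and
$\lambda<1$ denote positive constants, which may depend on $f$ and $g$ and may
change from line to line. We write $a\asymp b$ if $c\le a/b\le C$. The
\emph{nonlinearity} of a map $u$ on an interval $I$ is $|I|\sup_I|u''/u'|$. Put
\[
s_u(x,y)=\log\frac{u(x)-u(y)}{x-y},\qquad
L_u(x,y)=2s_u(x,y)-\log u'(x)-\log u'(y),
\]
\[
\omega_u=\partial_x\partial_ys_u
=\frac{u'(x)u'(y)}{(u(x)-u(y))^2}-\frac1{(x-y)^2}
=\frac{e^{-L_u}-1}{(x-y)^2},
\]
and write $s_u(I)=s_u(x,y)$ for $I=[x,y]$. We have
$s_{u\circ v}=s_u\circ v+s_v$, where $v$ acts on both variables, and the same
rule holds for $L$. Recall that a quasisymmetric map $u$ satisfies
\begin{equation}\label{qs}
c\,(|I|/|J|)^{1/\gamma}\le |u(I)|/|u(J)|\le C(|I|/|J|)^{\gamma}
\qquad\text{for } I\subset J .
\end{equation}

\begin{theorem}[Herman, \'Swi\c{a}tek; see \cite{Sw,Pe}]\label{HS}
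A normalized map $f=A\circ P$ of bounded type is quasisymmetrically conjugate
to a rotation. The constant depends only on $P$, on the variation of
$\log A'$, and on the bound for the partial quotients.
\end{theorem}

Thus $h$ and all the iterates of $f$ and $g$ are uniformly quasisymmetric. The
invariant measure $\mu$ of $f$ defines a metric, quasisymmetrically equivalent
to the usual one, for which $f$ is an isometry. Since the type is bounded, any
$n$ consecutive points of an orbit are $C/n$-dense and $c/n$-separated in this
metric. We use these facts without further comment. Let $d(I)$ be the Euclidean
distance from $I$ to the critical set.

\begin{lemma}\label{dist}
Let $|I|\le1$ and $I_i=f^i(I)$. If $I_0,\dots,I_{j-1}$ contain no critical
point, then $\sum_{i\le j}|I_i|\le C$. If moreover $l_i=|I_i|/d(I_i)\le K$ for
$i<j$, then, with constants depending also on $K$:
\begin{enumerate}
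\item $\sum_{i<j}l_i^2\le C$;
\item $|L_{f^j}|\le C$ on $I\times I$, and $f^j$ has nonlinearity at most $C$
on $I$;
\item if $A_1$ is $C^3$, the Schwarzian derivative satisfies
$|Sf^j|\le C/|I|^2$ on $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $j\le C/\mu(I)$, so the intervals $I_i$ have bounded overlap on the
circle. This gives the first assertion. Consider the $I_i$ whose $\mu$-distance
to the critical set lies between $2^r\mu(I)$ and $2^{r+1}\mu(I)$. Only
$r\ge-C$ occurs. By bounded overlap, the corresponding $l_i$ have bounded sum,
and by \eqref{qs} each is at most $C2^{-\gamma r}$. This proves (i).

On $I_i\times I_i$ we have $|\omega_P|\le C/d(I_i)^2$. Since
$\partial_xL_u(x,y)=2\int_x^y\omega_u(x,z)\,dz$, it follows that
$|\partial_xL_P|\le Cl_i^2/|I_i|$ and $|L_P|\le Cl_i^2$. Also
$|\partial_xL_{A_1}|\le C$ and $|L_{A_1}(x,y)|\le C|x-y|$. Adding along the
orbit, we get $|L_{f^j}|\le C$. Apply this to the three pairs formed from a
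point $x\in I$ and two other points of $I$, the three being $|I|/4$-separated.
Since $f^j$ is quasisymmetric, we obtain $(f^j)'(x)\asymp|I_j|/|I|$. The same
holds for the earlier iterates, and so the chain rule gives
$|\partial_xL_{f^j}|\le C/|I|$. Taking $|x-y|\ge|I|/2$ in
$\partial_xL_u=2\partial_xs_u-u''(x)/u'(x)$, we get (ii). Finally, (iii)
follows from (i), (ii) and the chain rule for the Schwarzian derivative.
\end{proof}

\subsection{Analytic maps}\label{analytic}

In this subsection there is one critical point, the origin, and its order
$\ell$ is an odd integer. After a smooth conjugacy, we may replace $P$ by the
entire map with $P(0)=0$ and $P'(z)=\mathrm{const}\cdot\sin^{\ell-1}\pi z$.

Let $q_n$ be the denominators of the convergents of the rotation number, and
let $T_n$ be the lift of $f^{q_n}$ whose translation number is closest to zero.
Let $J_n\ni0$ be the interval between $T_n(0)$ and $T_{n+1}(0)$. Put
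\[
\epsilon_n(h)=\sup_{x\in J_n}\left|\frac{h(x)}{|h(J_n)|}-\frac{x}{|J_n|}\right| .
\]
This quantity is subadditive under composition of conjugacies, and it is the
same for $h$ and $h^{-1}$.

We view renormalizations as circle maps, following Lanford \cite{La}. The
interval $X$ between $T_m(0)$ and $T_{m-1}T_m(0)$ is a fundamental domain of
$T_{m-1}$, and it contains $J_m$. A \emph{chart} is a diffeomorphism $\phi$
from $X$ onto an interval of length one, with $\phi(0)=0<\phi(T_m(0))$. It
extends to a homeomorphism of $\R$ by the rule $\phi\circ T_{m-1}=\phi-1$. Then
$R^mf=\phi\circ T_m\circ\phi^{-1}$ is a circle homeomorphism. Its partial
quotients are those of $f$ with the first $m$ removed, and $\phi(J_{m+j})$ is
its interval $J_j$.

A set of analytic critical circle maps of order $\ell$ is called
\emph{compact} if its elements are holomorphic in a common strip around $\R$,
and form a compact set for uniform convergence there. Consider the first return
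maps of two such maps to their intervals $J_n$, in the M\"obius coordinates
that send $T_{n+1}(0),0,T_n(0)$ to $-1,0,1$. Let $\delta_n$ be their uniform
distance, plus the difference between the two ratios $|T_n(0)/T_{n+1}(0)|$. We
use the next theorem in the uniform form stated in \cite[Section 2]{GMM}.

\begin{theorem}[de Faria--de Melo \cite{FM2}, Khmelev--Yampolsky \cite{KY}]
\label{an}
Let $\cK$ be a compact set of analytic critical circle maps with uniformly
bounded type. There are $C$ and $\lambda<1$ such that $\delta_n\le C\lambda^n$
for any two maps of $\cK$ with the same rotation number.
\end{theorem}

\begin{lemma}\label{aneps}
The admissible conjugacy $H$ between two such maps satisfies
$\epsilon_n(H)\le C\lambda^n$, with constants depending only on $\cK$.
\end{lemma}

\begin{proof}
The constants of Theorem \ref{HS} and Lemma \ref{dist} are uniform on $\cK$. In
particular, the branches of the normalized return maps are uniformly Lipschitz.
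Consider the iterates of $0$ of order at most $q_{n+j}$ that lie in $J_n$. Let
$e_n(j)$ be the largest displacement of one of them by $H$, in the M\"obius
coordinates of level $n$. Then $e_n(1)=0$. Each of these points is the image of
such a point in $J_{n+1}$ under a bounded number of returns to $J_n$. The
change of coordinates from level $n+1$ to level $n$ is a Lipschitz function of
the ratios. Hence $e_n(j)\le C(e_{n+1}(j-1)+\lambda^n)$, and so
$e_n(j)\le C^j\lambda^n$. The points considered are $C\lambda^j$-dense, so
$\epsilon_n(H)\le C^j\lambda^n+C\lambda^j$. Now take for $j$ a small fraction
of $n$.
\end{proof}

\begin{lemma}\label{criterion}
If $\epsilon_n(h)\le C\lambda^n$, then $h$ is a $C^{1+\alpha}$ diffeomorphism
for some $\alpha>0$.
\end{lemma}

\begin{proof}
Let $I'$ and $I''$ be the halves of a small interval $I$, and let $\vartheta>0$
be small. Choose $n$ with $\mu(J_n)\asymp\mu(I)^{1-\vartheta}$, and an interval
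$U\supset I$ with $\mu(U)=c\,\mu(J_n)$, where $c$ is small. Let $j$ be the
first time at which $f^j(U)\subset J_n$ on the circle. Lemma \ref{dist} applies
to $f^j$ on $U$ and to $g^j$ on $h(U)$. By \eqref{qs}, the distortion of these
maps on $I$ and $h(I)$ is at most $C\mu(I)^{\gamma\vartheta}$, and $f^j(I')$,
$f^j(I'')$ are longer than $c\,\mu(I)^{\vartheta/\gamma}|J_n|$. Therefore
\[
|s_h(I')-s_h(I'')|\le C\mu(I)^{\gamma\vartheta}
+C\lambda^n\mu(I)^{-\vartheta/\gamma}\le C|I|^\alpha
\]
for some $\alpha>0$, if $\vartheta$ is small enough. This is Carleson's
criterion \cite{Ca}: the values of $s_h$ on dyadic intervals converge uniformly
to an $\alpha$-H\"older function, which is $\log h'$.
\end{proof}

The next lemma replaces the diffeomorphic factors of an iterate by M\"obius
maps. This device comes from \cite{Su,FM1}.

\begin{lemma}\label{mob}
In the situation of Lemma \ref{dist}(ii), let $A_1$ be $C^{2+\nu}$, with
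$\nu\le1$, and let $\delta=\max_i|I_i|^\nu$ be small. There is a real symmetric
holomorphic map $G$ on the complex $c|I|$-neighborhood $V$ of $I$ such that
$|G'|\asymp|I_j|/|I|$ on $V$ and $|G-f^j|\le C\delta|I_j|$ on $I$.
\end{lemma}

\begin{proof}
Let $M_i$ be the M\"obius map that agrees with $A_1$ at the ends and at the
midpoint of $P(I_i)$. On this interval, $|A_1-M_i|\le C|I_{i+1}|^{2+\nu}$. Put
$G_0=\id$ and $G_{i+1}=M_i\circ P\circ G_i$, so that $G_i(I)=I_i$. We replace
the factors one at a time, beginning with the innermost. Since the remaining
iterate of $f$ has bounded distortion,
\[
|G_i-f^i|\le C|I_i|\sum_{n\le i}|I_n|^{1+\nu}\le C\delta|I_i|
\qquad\text{on } I .
\]

Rescale $I$ and $I_i$ to length one, and let $C_0$ be a bi-Lipschitz constant
for all the $f^i$. There is $C_1=C_1(C_0)$ with the following property: for any
$C_2$, if $c$ and $\delta$ are small enough and $|SG_i|\le C_2$ on $V$, then
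$C_1^{-1}\le|G_i'|\le C_1$ on $V$. Indeed, take $\rho$ with $C_2\rho^2$ small,
and $c,\delta\ll\rho$. In the $c$-neighborhood of a subinterval of length
$\rho$, the map $G_i$ is a M\"obius map composed with a map $C^1$ close to the
identity. The M\"obius map is controlled by the values of $G_i$ at the ends and
at the midpoint of the subinterval.

If these bounds on $G_i'$ hold for all $i<n$, and $c$ is small, then $G_i(V)$
lies within $d(I_i)/2$ of $I_i$. Hence $|SG_n|\le CC_1^2\sum_{i<n}l_i^2$ on
$V$. Choosing for $C_2$ a bound for the right hand side, we conclude by
induction.
\end{proof}

\subsection{Almost conjugacies}

We return to normalized $C^2$ maps $f$ and $g$ with an arbitrary model $P$.

\begin{lemma}\label{almost}
For every small $\varepsilon>0$ there are closed intervals $Y_\zeta$ around the
critical points $\zeta$, whose endpoints are at $\mu$-distance between
$\varepsilon$ and $2\varepsilon$ from $\zeta$, and $C^{1,1}$ circle
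diffeomorphisms $k$ and $\tilde k$, with the following properties:
\begin{enumerate}
\item $k\circ f=g\circ\tilde k$, the map $\tilde k$ fixes the critical points,
and $k=\tilde k$ outside $Y=\bigcup Y_\zeta$;
\item $h^{-1}\circ k$ and $h^{-1}\circ\tilde k$ move points by a
$\mu$-distance of at most $4\varepsilon$;
\item $k$ and $\tilde k$ have nonlinearity at most $C$ on every interval $I$
with $\mu(I)=\varepsilon$;
\item $k$ and $\tilde k$ are $C$-quasisymmetric.
\end{enumerate}
The constant $C$ does not depend on $\varepsilon$.
\end{lemma}

\begin{proof}
Distances in this proof refer to the $\mu$-metric. Let $n(x)\ge1$ be the first
time at which $f^{n(x)}(x)\in Y$, and put $\Pi(x)=f^{n(x)}(x)$. For any choice
of the endpoints, $n(x)\le C_0/\varepsilon$. Let $Z$ consist of the critical
points and the endpoints of the $Y_\zeta$. An orbit segment of length
$2C_0/\varepsilon+1$ has a bounded number of points in an interval of length
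$\varepsilon$. So we can choose the endpoints one after another, in such a way
that each endpoint $z$ is at distance at least $c\varepsilon$ from $f^i(z')$
whenever $z'\in Z$, $|i|\le C_0/\varepsilon$ and $(z',i)\ne(z,0)$.

The points of $\Pi(Z)$ are then $c\varepsilon$-separated from $\partial Y$.
They are also $c\varepsilon$-separated from each other. Indeed, if $\Pi(z)$ and
$\Pi(z')$ were closer, with $n(z)<n(z')$, then $f^{n(z')-n(z)}(z')$ would be
close to $z$. This contradicts the choice of $z$ if $z$ is an endpoint, and the
minimality of $n(z')$ if $z$ is critical.

Define $k\colon Y_\zeta\to h(Y_\zeta)$ to be a $C^2$ diffeomorphism which
agrees with $h$ on $\Pi(Z)$, has derivative $|h(Y_\zeta)|/|Y_\zeta|$ there, and
has at each endpoint $z$ the same derivative as
$g^{-n(z)}\circ k\circ f^{n(z)}$. By Lemma \ref{dist}, all the prescribed
slopes are comparable, so $k$ can be chosen with bounded nonlinearity. For
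$x\notin Y$, put $k(x)=g^{-n(x)}\circ k\circ f^{n(x)}(x)$. The function $n$
jumps only at points that land on $\partial Y$, and there the conditions at the
endpoints make $k$ continuously differentiable. Property (ii) is clear. The
orbit of $x$ stays at distance at least $\varepsilon$ from the critical set
until it lands, so (iii) for $k$ follows from Lemma \ref{dist}.

Let $\tilde k=g^{-1}\circ k\circ f=P^{-1}\circ\hat k\circ P$, where
$\hat k=A_2^{-1}\circ k\circ A_1$. It equals $k$ outside $Y$. Since
$k(f(\zeta))=g(\zeta)$, the map $\hat k$ fixes $\zeta$. Taking $\zeta=0$, we
have on $Y_\zeta$
\begin{equation}\label{root}
\tilde k'(x)=\hat k'(y)\,\bigl(\hat k(y)/y\bigr)^{1/\ell-1},
\qquad y=p_\ell(x).
\end{equation}
This gives (iii) for $\tilde k$. Finally, (iv) follows from (ii) and the
quasisymmetry of $h$ on scales larger than $C\varepsilon$, and from (iii) on
smaller scales.
\end{proof}

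Note that $k^{-1}$ and $\tilde k^{-1}$ have the same properties, with the roles
of $f$ and $g$ exchanged.

\section{Varying the energy}

\subsection{The energy of a diffeomorphism}

Let $u$ be a $C^{1,1}$ circle diffeomorphism, or a $C^{1,1}$ diffeomorphism of
$\R$ equal to the identity outside a compact set. Then $s_u$ and its gradient
are $O(1/(1+|x-y|))$. We define
\[
E(u)=\langle s_u,s_u\rangle,\qquad\text{where}\quad
\langle a,b\rangle=\iint\partial_xa\,\partial_yb\,dx\,dy .
\]
The integral is over $\R^2/\Z(1,1)$ in the first case, and over $\R^2$ in the
second. The pairing is symmetric on symmetric functions, and it is unchanged
when the same diffeomorphism is applied to both variables. Hence
$E(u^{-1})=E(u)$, and
\begin{equation}\label{change}
E(v\circ k\circ u^{-1})-E(k)=\langle 2s_k+\theta,\theta\rangle,
\qquad \theta=s_v\circ k-s_u .
\end{equation}
This also holds for $u=v=P$, provided $k$ and $P\circ k\circ P^{-1}$ are
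$C^{1,1}$ diffeomorphisms.

\begin{lemma}\label{flux}
The maps of Lemma \ref{almost} satisfy $|E(k)-E(\tilde k)|\le C$.
\end{lemma}

\begin{proof}
We change the map on one component of $Y$ at a time. The intermediate maps also
satisfy (ii)--(iv), so we may assume that $Y$ is one interval. Let
$\theta=s_{\tilde k}-s_k$ and $S=s_{\tilde k}+s_k-2s_k(Y)$. The difference of
the energies is $\langle S,\theta\rangle$. Let $\chi$ be a cutoff function
equal to $1$ on $2Y\times2Y$ and supported in $3Y\times3Y$, where $2Y$ and $3Y$
are concentric dilates of $Y$. By (iii), the gradients of $\chi S$ and $\theta$
are $O(1/|Y|)$ on $3Y\times3Y$, so $\langle\chi S,\theta\rangle$ is bounded.

Integrating by parts, the rest is $-\iint(1-\chi)S(\omega_{\tilde k}-\omega_k)$.
Up to symmetry and translation, the integrand is supported where $x\in Y$ and
$y\notin2Y$. There
\[
|\omega_{\tilde k}-\omega_k|\le\sum_{u=k,\tilde k}
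\frac{u'(x)u'(y)}{(u(x)-u(y))^2},\qquad
|S|\le C+C\left|\log\frac{|u(x)-u(y)|}{|u(Y)|}\right|\quad(u=k,\tilde k),
\]
by \eqref{qs}. After the change of variables by $u$, each of the two integrals
is seen to be bounded.
\end{proof}

\subsection{Conjugating by a power map}

\begin{proposition}\label{power}
Let $H$ be an increasing homeomorphism of $\R$ which fixes $0$ and is the
identity outside a compact set. Suppose that
$H_\ell=p_\ell\circ H\circ p_\ell^{-1}$ is a $C^{1,1}$ diffeomorphism, and that
$|H(x)|\le K|H(y)|$ whenever $|x|\le e|y|$. Put $w(x)=\log(H(x)/x)$. Then
\[
E(H_\ell)-E(H)\ge c(\ell,K)\iint_{\R^2}\frac{(w(x)-w(y))^2}{(x-y)^2}\,dx\,dy .
\]
\end{proposition}

\begin{proof}
In logarithmic coordinates the power map is a dilation, and Taylor's formula
expresses $\Delta=E(H_\ell)-E(H)$ through two nonnegative functions $U^+$ and
$U^-$. They come from the pairs of points on the same side and on opposite
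sides of $0$. The weight of $U^+$ is positive, while that of $U^-$ changes
sign. The main point is that a triangle inequality absorbs the negative part.

We turn to the details. Approximate $H_\ell$ in $C^1$, with bounded second
derivatives, by smooth maps that are linear near $0$. By \eqref{root}, the
corresponding maps $H$ converge in the same sense, and so both energies
converge. By Fatou's lemma, we may assume that $H_1=H$ and $H_\ell$ are smooth,
and linear near $0$. For such a map $u$, the function $s=s_u$ satisfies
\[
\partial_xs\,\partial_ys=-\partial_x\partial_ys
+\frac{\partial_xs-\partial_ys}{x-y}.
\]
Integrating by parts, we get $E(u)=\iint L_u(x,y)(x-y)^{-2}dx\,dy$.

For signs $\sigma,\sigma'$, put $u_\sigma(t)=\log|H(\sigma e^t)|$ and
$a=u_\sigma(t+r)-u_{\sigma'}(t)$. Let
\[
\kappa^+_\tau(r)=\frac{\tau^2}{4\sinh^2(\tau r/2)},\qquad
\kappa^-_\tau(r)=\frac{\tau^2}{4\cosh^2(\tau r/2)} .
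\]
For $\tau=1$ or $\ell$, the substitution $x=\sigma e^{\tau(t+r)}$,
$y=\sigma'e^{\tau t}$ gives
\[
E(H_\tau)=\sum_{\sigma,\sigma'}\iint\kappa(r)
\log\frac{\kappa(r)}{\kappa(a)\,u_\sigma'(t+r)\,u_{\sigma'}'(t)}\,dt\,dr,
\qquad \kappa=\kappa_\tau^{\sigma\sigma'} .
\]
Since $(\log\kappa^\pm_\tau)''=\pm2\kappa^\pm_\tau$, Taylor's formula gives
\[
\kappa(r)\log\frac{\kappa(r)}{\kappa(a)}=-\kappa'(r)(a-r)
-2\sigma\sigma'\int\kappa(r)\kappa(b)\,[\sgn(b-r)(a-b)]_+\,db .
\]
Restrict the integration to $|r|>\epsilon$. Put
$\bar\kappa=\kappa^+_\tau+\kappa^-_\tau$ and
$\Theta=\sum_\sigma\int\log u_\sigma'$. The terms linear in $a-r$ and the terms
$\log u'$ contribute
\[
2\int_{|r|>\epsilon}\bigl(w(0)\,r\bar\kappa'(r)-\Theta\,\bar\kappa(r)\bigr)\,dr .
\]
Now $\int_\epsilon^\infty\bar\kappa=\tau/\sinh\tau\epsilon=1/\epsilon+O(\epsilon)$
and $\int_\epsilon^\infty r\bar\kappa'=-2/\epsilon+O(\epsilon)$. So this
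contribution is independent of $\tau$ up to $O(\epsilon)$. Letting
$\epsilon\to0$, we obtain
\begin{equation}\label{crofton}
\begin{split}
\frac\Delta2={}&\iint\bigl(\kappa_1^+(r)\kappa_1^+(b)
-\kappa_\ell^+(r)\kappa_\ell^+(b)\bigr)\,U^+\,dr\,db\\
&+\iint\bigl(\kappa_\ell^-(r)\kappa_\ell^-(b)
-\kappa_1^-(r)\kappa_1^-(b)\bigr)\,U^-\,dr\,db,
\end{split}
\end{equation}
where
\[
U^\pm(r,b)=\sum_{\sigma\sigma'=\pm}\int
\bigl[\sgn(b-r)\bigl(u_\sigma(t+r)-u_{\sigma'}(t)-b\bigr)\bigr]_+dt .
\]
Let $z=(r,b)$ and $z'=(r',b')$ lie on the same side of the diagonal. Adding and
subtracting $u_\sigma(t+r')$, we see that
\begin{equation}\label{triangle}
U^-(z+z')\le U^+(z)+U^-(z').
\end{equation}

We estimate \eqref{crofton} on each ray $(r,b)=\rho(e_1,e_2)$, where
$(e_1,e_2)$ is a unit vector off the axes and the diagonal. In polar
coordinates the two weights become $\Gamma$ and $G_\ell-G_1$, where
\[
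\Gamma(\rho)=\rho\bigl(\kappa_1^+(r)\kappa_1^+(b)
-\kappa_\ell^+(r)\kappa_\ell^+(b)\bigr),\qquad
G_\tau(\rho)=\rho\,\kappa^-_\tau(r)\kappa^-_\tau(b).
\]
Let $V(r)=r\coth(r/2)-2=4r^2\sum_{n\ge1}(r^2+4\pi^2n^2)^{-1}$. Differentiating
in $\tau$, we get
\begin{equation}\label{Gamma}
\Gamma(\rho)=\int_1^\ell\rho\,\kappa^+_\tau(r)\kappa^+_\tau(b)
\bigl(V(\tau r)+V(\tau b)\bigr)\frac{d\tau}\tau .
\end{equation}
Both $r^2\kappa^+_\tau(r)$ and $V(r)/r^2$ decrease with $|r|$, so
$\rho\Gamma(\rho)$ is decreasing. The function $G_1-G_\ell$ is given by
\eqref{Gamma} with $\kappa^-$ in place of $\kappa^+$ and $\tanh$ in place of
$\coth$. Hence $G_1-G_\ell\le\Gamma$.

The ratio $G_\ell/G_1$ decreases from $\ell^4$ to $0$. So $G_\ell-G_1$ is
positive on an interval $(0,\rho_0)$ and negative beyond it. Let $m_+$ and
$m_-$ be the integrals of its positive and negative parts. Then
$m_+-m_-=(\ell^2-1)\int G_1>0$. Let $\varpi$ be the probability measure
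$(G_\ell-G_1)_+\,d\rho/m_+$. By \eqref{triangle},
$U^-(\rho)\le U^-(\rho')+U^+(\rho-\rho')$ for $\rho'<\rho_0<\rho$. Integrating
against $(G_1-G_\ell)_+(\rho)\,d\rho\,d\varpi(\rho')$, we get
\[
\int(G_1-G_\ell)_+\,U^-d\rho\le m_-\int U^-d\varpi
+\iint\Gamma(\rho+\rho')\,U^+(\rho)\,d\varpi(\rho')\,d\rho .
\]
Since $\Gamma(\rho+\rho')\le\Gamma(\rho)\rho/(\rho+\rho')$, the contribution of
the ray to \eqref{crofton} is at least
\[
(m_+-m_-)\int U^-d\varpi
+\iint\frac{\rho'}{\rho+\rho'}\,\Gamma(\rho)\,U^+(\rho)\,d\varpi(\rho')\,d\rho .
\]
The functions $G_\tau$, and hence $m_\pm$ and $\varpi$, depend continuously on
the direction over the whole unit circle. By \eqref{Gamma},
$\Gamma(\rho)/\rho\ge c/r^2$ for bounded $\rho$. Therefore there is
$c_0=c_0(\ell)>0$ such that, for every $R$,
\[
\Delta\ge c(\ell,R)\left(\iint_{|z|\le R}\frac{U^+}{r^2}\,dr\,db
+\iint_{|z|\le 4c_0}U^-\,dr\,db\right).
\]

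For $|r|\le1$ we have $|a|\le\log K$. Take $R=2+\log K$ and integrate in $b$.
With $m_{\sigma\sigma'}(r)^2=\int(a-r)^2dt$, this gives
\[
\sum_\sigma\int_{|r|\le1}\frac{m_{\sigma\sigma}(r)^2}{r^2}\,dr
+\int_{|r|\le\min\{1,c_0\}}m_{+-}(r)^2\,dr\le C\Delta .
\]
Since $a-r=w(\sigma e^{t+r})-w(\sigma'e^t)$, the triangle inequality in
$L^2(dt)$ now gives $m_{\sigma\sigma'}(r)\le C(1+|r|)\sqrt\Delta$ for all $r$.
The integral in the statement is
$\sum_{\sigma,\sigma'}\int\kappa_1^{\sigma\sigma'}m_{\sigma\sigma'}^2\,dr$, so
it is at most $C\Delta$.
\end{proof}

Fix a small $\delta>0$, independent of $\varepsilon$, such that $P$ is a pure
power on the $2\delta$-neighborhood of each critical point and on its images
under $\tilde k$ and $\tilde k^{-1}$. Put
\[
\cD(\tilde k)=\sum_\zeta\iint_{[\zeta-\delta,\zeta+\delta]^2}
\frac{(w_\zeta(x)-w_\zeta(y))^2}{(x-y)^2}\,dx\,dy,\qquad
w_\zeta(x)=\log\frac{\tilde k(x)-\zeta}{x-\zeta}.
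\]

\begin{lemma}\label{gain}
We have
$E(P\circ\tilde k\circ P^{-1})-E(\tilde k)\ge c\,\cD(\tilde k)-C$.
\end{lemma}

\begin{proof}
By \eqref{change}, the left hand side is $\langle S,\theta\rangle$, where
$\theta=s_P\circ\tilde k-s_P$ and $S=2s_{\tilde k}+\theta$. Let $\chi_\zeta$ be
a cutoff function equal to $1$ near $(\zeta,\zeta)$ and supported in
$[\zeta-\delta,\zeta+\delta]^2$, and let $\chi=\sum\chi_\zeta$. Then
\[
\langle(1-\chi)S,\theta\rangle=-\iint(1-\chi)\,S\,
\bigl(\tilde k'(x)\tilde k'(y)\,\omega_P\circ\tilde k-\omega_P\bigr).
\]
Away from the points $(\zeta,\zeta)$ we have $|\omega_P|\le C(1+|x-y|)^{-2}$.
The maps $\tilde k$ and $P$ are uniformly bi-H\"older, so
$|S|\le C+C\log^+(1/|x-y|)$, and the same holds with
$|\tilde k(x)-\tilde k(y)|$ in place of $|x-y|$. Hence this integral is
bounded.

Take $\zeta=0$. Extend the restriction of $\tilde k$ to $[-\delta,\delta]$ to a
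$C^{1,1}$ diffeomorphism $H$ of $\R$ equal to the identity outside $[-2,2]$.
To do so, interpolate linearly and round off the corners in very small
neighborhoods. Then $H$ is uniformly bi-H\"older on bounded sets, and it
satisfies the hypotheses of Proposition \ref{power} with a uniform $K$. The
function $\omega_{p_\ell}$ is continuous off the origin and homogeneous of
degree $-2$, and the function $S$ associated with $H$ vanishes when
$|x|,|y|\ge2$. So the computation above also shows that
$E(H_\ell)-E(H)=\langle\chi_\zeta S,\theta\rangle+O(1)$, with the same first
term. We conclude by Proposition \ref{power}.
\end{proof}

\subsection{The square function}

Let $k$ be a $C^{1,1}$ circle diffeomorphism. Let $\|\cdot\|$ be the norm of
$L^2(\R/\Z\times(0,\infty),dx\,dt/t)$. For two intervals $J$ and $J'$, put
\[
\varrho(J,J')=\|s_k(x+tJ)-s_k(x+tJ')\| .
\]
This is a finite pseudometric. It is unchanged when the same increasing affine
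map is applied to $J$ and $J'$. Let $N(k)$ be the supremum of $\varrho(J,J')$
over the pairs $J\subset J'$ with a common endpoint and $|J'|\le e|J|$. Moving
one endpoint at a time, we get
\begin{equation}\label{nested}
\varrho(J,J')\le N(k)\bigl(2+\log(|J'|/|J|)\bigr)\qquad\text{for } J\subset J' .
\end{equation}

\begin{lemma}\label{entropy}
We have $-\int_0^1\log k'\le CN(k)^2$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
If $I'$ and $I''$ are the halves of $I=[x,x+t]$, then
\[
s_k(I)-\frac{s_k(I')+s_k(I'')}2=\log\cosh\frac{s_k(I')-s_k(I'')}2
\le\frac{(s_k(I')-s_k(I''))^2}8 .
\]
Integrate against $dx\,dt/t$. By Frullani's formula, the left hand side gives
$-\log2\int_0^1\log k'$.
\end{proof}

\begin{lemma}\label{loss}
If $u$ and $v$ are $C^2$ circle diffeomorphisms, then
\[
|E(v\circ k\circ u^{-1})-E(k)|\le C\bigl(1+N(k)+N(k^{-1})\bigr),
\]
where $C$ depends only on $u$, $v$ and the quasisymmetry constant of $k$.
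\end{lemma}

\begin{proof}
By \eqref{change}, the difference equals
\[
E(u)+E(v)-2\langle s_v\circ k,s_u\rangle-2\langle s_k,s_u\rangle
-2\langle s_{k^{-1}},s_v\rangle .
\]
The third term is at most $C\iint k'(x)(1+|x-y|)^{-2}\le C$. By symmetry, it
remains to bound $\langle s_k,s_u\rangle$. Since $s_u$ is $C^1$, this is the
limit of $-\iint_{|x-y|>\epsilon}s_k\,\omega_u$. The region $|x-y|>1$ gives a
bounded contribution. Let $\varphi=\log u'$. For $0<t\le1$,
\[
\omega_u(x,x+t)=\frac{\Psi_t(x)}t+O(1),\qquad
\Psi_t(x)=\frac1t\left(\varphi(x)+\varphi(x+t)-\frac2t\int_x^{x+t}\varphi\right).
\]
By \eqref{qs}, the term $O(1)$ also gives a bounded contribution. The Fourier
coefficients of $\Psi_t$ satisfy
$|\widehat\Psi_t(n)|\le C\min\{|tn|,|tn|^{-1}\}\,|\widehat{\varphi'}(n)|$. Put
$\sigma_t(x)=s_k(x,x+t)$. By the Cauchy--Schwarz inequality,
\[
\int_0^1\left|\int\sigma_t\Psi_t\,dx\right|\frac{dt}t\le C\|\varphi'\|_{L^2}
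\left(\int_0^1\sum_n\min\{1,|tn|\}\,|\widehat\sigma_t(n)|^2\,\frac{dt}t\right)^{1/2}.
\]
Now $\min\{1,|tn|\}\le C\int_1^\infty|e^{2\pi intK}-1|^2K^{-2}dK$. By
Plancherel's theorem and \eqref{nested}, the expression in parentheses is at
most
\[
C\int_1^\infty\varrho([0,1],[K,K+1])^2\,\frac{dK}{K^2}\le CN(k)^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{transfer}
The maps of Lemma \ref{almost} satisfy $N(k)^2\le C(1+\cD(\tilde k))$.
\end{lemma}

\begin{proof}
We first bound $N(k)$ by the distortion of cross-ratios. We then follow each
quadruple of points under $f$ until it comes close to $Y$, and add up the
errors.

For $Q=(x_1<x_2<x_3<x_4)$, put
\[
\Cr_u(Q)=s_u(x_1,x_3)-s_u(x_2,x_3)-s_u(x_1,x_4)+s_u(x_2,x_4).
\]
This is additive under composition, and it vanishes for M\"obius maps. Let $K$
be large, $e\le b\le e^2$, and $Q=x+t(-b,-1,0,K)$. Put $J=[x_1,x_2]$ and
$J'=[x_2,x_4]$. By \eqref{qs},
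\[
|s_k(J\cup J')-s_k(J')|
=\left|\log\frac{1+|k(J)|/|k(J')|}{1+|J|/|J'|}\right|
\le CK^{-\gamma}|s_k(J)-s_k(J')| .
\]
So, by \eqref{nested},
\[
\varrho([-b,0],[-1,0])\le\|\Cr_k(Q)\|+CK^{-\gamma}(\log K)\,N(k).
\]
The mirror image of this inequality holds too. By the triangle inequality,
$N(k)$ is at most twice the supremum of the left hand sides. Since $N(k)$ is
finite, we can fix $K$ so that the last term is absorbed. It therefore suffices
to prove
\begin{equation}\label{goal}
\|\Cr_k(Q)\|^2\le C(1+\cD(\tilde k)),
\end{equation}
where $Q$ has convex hull $I=[x,x+t]$ and a fixed shape with three comparable
gaps. The range $t\ge1$ contributes a bounded amount, so we assume $t\le1$.

Let $Q_i=f^i(Q)$ and $I_i=f^i(I)$. All these quadruples, and their images under
$k$, $P$ and $P\circ k$, have comparable gaps. Let $j=j(I)\ge0$ be the first
time at which $\dist(I_j,Y)\le|I_j|$. Then $k(I_i)=g^i(k(I))$ for $i\le j$, and
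Lemma \ref{dist} applies to $f^j$ on $I$ and to $g^j$ on $k(I)$.

Let $\Lambda=dx\,dy/(x-y)^2$ be the Liouville measure on the intervals of the
circle of length at most one, so that $dx\,dt/t=|I|\,d\Lambda$. Let $I'$ be the
interval between two specified points of $Q$. We claim that, for every function
$\Phi\ge0$,
\begin{equation}\label{schur}
\int\sum_{i\le j(I)}\Phi(f^i(I'))\,|I|\,d\Lambda(I)\le C\int\Phi\,d\Lambda .
\end{equation}
Indeed, by Lemma \ref{dist}(ii), the injective map $I\mapsto J=f^i(I')$
distorts $\Lambda$ by a bounded factor on the set $\{j(I)\ge i\}$. For a given
$J$, the lengths $|f^{-i}(J)|$ that occur have bounded sum, by the first
assertion of Lemma \ref{dist}. This proves \eqref{schur}. So it suffices to
bound $\Cr_k(Q)^2$ by a bounded number of sums as in \eqref{schur}, each with
$\int\Phi\,d\Lambda\le C(1+\cD(\tilde k))$. Since $k\circ f=g\circ k$ outside
$Y$,
\[
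\Cr_k(Q)=\sum_{i<j}\bigl(\Cr_{A_1}(PQ_i)-\Cr_{A_2}(PkQ_i)\bigr)
+\sum_{i<j}\bigl(\Cr_P(Q_i)-\Cr_P(kQ_i)\bigr)+\Cr_k(Q_j).
\]
We treat the three parts in turn.

\emph{The diffeomorphisms.} For $A=A_1$ or $A_2$, put
\[
\beta(J)=|J|+\frac1{|J|}\,\inf_{a\text{ affine}}
\left(\frac1{|J|}\int_J|A'-a|^2\right)^{1/2}.
\]
On $J$, the map $A$ is within $C|J|^2\beta(J)$ of a quadratic polynomial with
bounded second derivative. Hence $|\Cr_A|\le C|J|\beta(J)$ on quadruples with
hull $J$ and comparable gaps. Let $\Psi(J)=|J|\beta(J)^2$. Taking for $a$ the
linear interpolation of $A'$, Plancherel's theorem gives, as in \cite{Do},
\[
\int_0^3\!\!\int_0^1\beta([x,x+t])^2\,dx\,\frac{dt}t\le C(1+\|A''\|_{L^2}^2).
\]
It follows that $\int\Psi(u(J))\,d\Lambda(J)\le C$ for $u=P$ and $u=P\circ k$.
Indeed, $\Psi(u(J))\le C\Psi(J')$ whenever $u(J)\subset J'\subset3u(J)$. For
given $J$ these intervals $J'$ have a definite Liouville measure, and for given
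$J'$ these intervals $J$ have bounded measure, because $u$ is quasisymmetric.
By Lemma \ref{dist} and the Cauchy--Schwarz inequality,
\[
\Bigl(\sum_{i<j}|u(I_i)|\,\beta(u(I_i))\Bigr)^2\le C\sum_{i<j}\Psi(u(I_i)),
\]
which has the required form.

\emph{The model.} If $I_i$ is not contained in the $\delta$-neighborhood of a
critical point, then $|\Cr_P(Q_i)|\le C|P(I_i)|^2$ and
$|\Cr_P(kQ_i)|\le C|Pk(I_i)|^2$. These terms are covered by the last estimate.
Otherwise, take $\zeta=0$ and $w=w_\zeta$. For $xy>0$ and $r=\log(x/y)$,
\[
s_P(x,y)=\frac{\ell-1}2\log(xy)+\log\frac{\sinh(\ell r/2)}{\sinh(r/2)} .
\]
The first term cancels in $\Cr_P$, and the derivative of the second is $O(r)$.
On $I_i$ we have $k=\tilde k$, and this map changes $r$ by $w(x)-w(y)$. Hence
\[
|\Cr_P(Q_i)-\Cr_P(kQ_i)|\le C(l_i+l_i')\sum_{x,y\in Q_i}|w(x)-w(y)| ,
\]
where $l_i$ and $l_i'$ are the numbers of Lemma \ref{dist} for $f$ and for $g$.
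By Lemma \ref{dist}(i) and the Cauchy--Schwarz inequality, we get sums as in
\eqref{schur} with $\Phi([x,y])=(w(x)-w(y))^2$. The integral of this function
is at most $\cD(\tilde k)$.

\emph{The last quadruple.} Let $Y_\zeta$ be the component of $Y$ closest to
$I_j$. If $I_j$ is not contained in the $\delta$-neighborhood of $\zeta$, then
$|I_j|\ge c$ and $|\Cr_k(Q_j)|\le C$. If $|I_j|\le|Y_\zeta|$, then
$|\Cr_k(Q_j)|\le C|I_j|/|Y_\zeta|$, by Lemma \ref{almost}(iii). In the
remaining case, \eqref{qs} gives
\[
|\Cr_k(Q_j)-\Cr_{\tilde k}(Q_j)|\le C(|Y_\zeta|/|I_j|)^\gamma .
\]
The squares of these three bounds have bounded $\Lambda$-integral over the
intervals concerned. In the remaining case we must still estimate
$\Cr_{\tilde k}(Q_j)$. Take $\zeta=0$, and let $y$ be the point of $Q_j$
farthest from $0$. Then $|y|\asymp|I_j|$, and for $x\in Q_j$,
\[
|\tilde k(x)-e^{w(y)}x|\le|\tilde k(y)|\,|w(x)-w(y)| .
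\]
The gaps of $\tilde k(Q_j)$ and of $e^{w(y)}Q_j$ are comparable to
$|\tilde k(y)|$. Hence $|\Cr_{\tilde k}(Q_j)|\le C\sum_{x\in Q_j}|w(x)-w(y)|$,
which again has the required form. This proves \eqref{goal}.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{ac}}

Let $k$ and $\tilde k$ be given by Lemma \ref{almost}, and put
\[
N=N(k)+N(k^{-1}),\qquad \cD=\cD(\tilde k)+\cD(\tilde k^{-1}).
\]
Let $\hat k=P\circ\tilde k\circ P^{-1}=A_2^{-1}\circ k\circ A_1$. We apply
Lemma \ref{gain} to $\tilde k$ and to its inverse, and then Lemmas \ref{flux}
and \ref{loss}. This gives
\[
c\,\cD-C\le E(\hat k)-E(\tilde k)\le E(\hat k)-E(k)+C\le C(1+N).
\]
By Lemma \ref{transfer}, applied to $k$ and to its inverse,
$N^2\le C(1+\cD)\le C(1+N)$. Since $N$ is finite, it is bounded independently
of $\varepsilon$. By Lemma \ref{entropy}, the integrals
\[
\int_0^1k'\log k'=-\int_0^1\log(k^{-1})',\qquad
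\int_0^1(k^{-1})'\log(k^{-1})'=-\int_0^1\log k'
\]
are bounded as well. So the derivatives of $k$ and of $k^{-1}$ are uniformly
integrable. As $\varepsilon\to0$, these maps converge uniformly to $h$ and
$h^{-1}$, which are therefore absolutely continuous. The derivatives converge
weakly in $L^1$, and by convexity the two bounds pass to the limit. Their sum
bounds $\int_0^1(h'-1)\log h'$. \qed

\subsection{Proof of Theorem \ref{notlip}}

We may assume that $f=A\circ P$. We construct smooth diffeomorphisms $h_n$ and
$A_n$, starting from $h_0=\id$ and $A_0=A$, such that $h_n$ fixes the critical
points and $f_n=A_n\circ P=h_n\circ f\circ h_n^{-1}$. The changes in
$\log h_n'$ will add up at one place, while the changes in $A_n''/A_n'$ will be
almost orthogonal.

\emph{One step.} Let $\varepsilon$ be very small, depending on everything
constructed so far, and let $q=[1/\varepsilon]$. There is an interval $I$ with
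$\mu(I)=c\varepsilon$ such that the intervals $f^j(I)$, $0\le j\le q$, are
disjoint and stay at $\mu$-distance at least $c\varepsilon$ from the critical
set. Put $I_j=h_nf^j(I)$. By Lemma \ref{dist}, the maps
$h_nf^j\colon I\to I_j$ and their inverses are $C^3$ bounded after rescaling.
Every interval of $\mu$-length $C\varepsilon$ contains one of the $f^j(I)$. So,
for a fixed open set $O$, the $I_j$ contained in $O$ have total length at least
$c|O|$. These constants do not depend on $n$, because $h_n$ is almost affine on
small scales.

Fix a smooth vector field with compact support in the interior of $I$, whose
rescaling to unit length is independent of $I$, and which has a zero with
derivative $1$. Let $\phi_j^t$ be the flow of its image on $I_j$. Let
$0<\tau\le1$, and let $t_0=0,t_1,\dots,t_q=0$ satisfy
$|t_j-t_{j-1}|\le\tau|I_j|$. Define $H=\phi_j^{t_j}$ and
$\psi=\phi_j^{t_j-t_{j-1}}$ on $I_j$ for $j\ge1$, and $H=\psi=\id$ elsewhere.
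Then $H\circ f_n\circ H^{-1}=\psi\circ f_n$. Put $h_{n+1}=H\circ h_n$ and
$A_{n+1}=\psi\circ A_n$. As $\varepsilon\to0$, we have $H\to\id$ in $C^0$ and
$\psi\to\id$ in $C^1$. So we can keep $A_n'\asymp1$. The increment
\[
b_n=A_{n+1}''/A_{n+1}'-A_n''/A_n'=(\log\psi'\circ A_n)'
\]
satisfies $|b_n|\le C\tau$, and it tends weakly to $0$ as $\varepsilon\to0$.

\emph{A block of steps.} Given a small $\eta>0$ and an integer $M$, we perform
$M$ steps with $\tau=c_1\eta/\sqrt M$, where $c_1$ is a small constant. Let
$e_n$ be the sum of the increments made in this block before step $n$. Taking
$\varepsilon$ small at each step, we have
$\|e_{n+1}\|_{L^2}^2\le\|e_n\|_{L^2}^2+C\tau^2$. So
$\|e_n\|_{L^2}\le\eta/2$, and the open set $O=A_n(\{|e_n|<\eta\})$ has measure
at least $c$. We allow $t_j\ne t_{j-1}$ only when $I_j\subset O$. It follows
that $|e_n|\le\eta+C\tau\le2\eta$ throughout the block.

Let $t_j$ increase as fast as is allowed until a third of the available length
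has been used, and then return to $0$. Then $t_j\ge c\tau$ on a range of
consecutive indices whose size tends to infinity as $\varepsilon\to0$. Since
$f_n$ is minimal, one of the corresponding $I_j$ lies in any interval
prescribed in advance. At the marked zero of the vector field in this $I_j$, we
have $\log H'=t_j$. Thus we can choose nested intervals $U_n$ such that
\[
\inf_{U_{n+1}}\log h_{n+1}'\ge\inf_{U_n}\log h_n'+c\tau .
\]
The gain over the block is at least $c\eta\sqrt M$.

\emph{The limit.} Use successive blocks with $\sum\eta_i$ as small as we
please, and with $\eta_i\sqrt{M_i}\ge1$. Then $A_n$ converges in $C^2$ to a
diffeomorphism $\tilde A$ close to $A$. If the numbers $\varepsilon$ decrease
fast enough, $h_n$ converges to a homeomorphism $h$ with
$|h(U_n)|\ge|h_n(U_n)|/2$ for all $n$. This $h$ is an admissible conjugacy
between $f$ and $\tilde A\circ P$, and $|h(U_n)|/|U_n|\to\infty$. \qed

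\subsection{Proof of Lemma \ref{shadow}}

We use the conventions of Section \ref{analytic}, and we may assume $\nu\le1$.
Put $\xi=T_{m-1}$ and $\eta=T_m$. Rescale linearly, so that $\xi(0)=1$. Then
$\eta(0)<0<\xi\eta(0)<1$, and these points are at definite distances from each
other. Here and below, a \emph{definite} size is one bounded below
independently of $m$, and \emph{small} means at most $C\lambda^m$.

Let $U$ be a sufficiently narrow definite neighborhood of $[0,1]$. The
intervals $f^i(U)$, $0<i<q_m$, stay at $\mu$-distance at least $c\,\mu(U)$ from
the critical point. Apply Lemma \ref{mob} to $f^{q_m-1}$ on $f(U)$, and replace
also the first factor $A_1$ by a M\"obius map. We get a bounded holomorphic map
$\tilde\eta$ on a definite complex neighborhood of $[0,1]$, such that
$|\tilde\eta'(z)|\asymp|z|^{\ell-1}$ and $\tilde\eta-\eta$ is small on $U$. In
the same way we get $\tilde\xi$ near $[\eta(0),0]$. Adding a small constant, we
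arrange that $\tilde\xi(\eta(0))=\xi\eta(0)$.

The map $\tilde\xi$ is univalent on a definite disk around $\eta(0)$. Use it to
glue together the two ends of a thin, definite, symmetric neighborhood of
$X=[\eta(0),\xi\eta(0)]$. The result is an annulus, with an antiholomorphic
involution that fixes the circle obtained from $X$. Its uniformization gives a
real symmetric holomorphic map $\phi$ on a definite neighborhood of $X$, with
$\phi(0)=0$ and $\phi\circ\tilde\xi=\phi-1$ near $\eta(0)$. By Koebe's theorem
$|\phi'|\asymp1$, and the restriction of $\phi$ to $X$ is a chart with bounded
nonlinearity. We define $R^mf$ by this chart. Thus
\[
R^mf\circ\phi=\phi\circ\eta\ \text{ on }[0,\xi\eta(0)],\qquad
R^mf\circ\phi=\phi\circ\eta\circ\xi+1\ \text{ on }[\eta(0),0].
\]

Let $F_+=\phi\circ\tilde\eta\circ\phi^{-1}$ and
$F_-=\phi\circ\tilde\eta\circ\tilde\xi\circ\phi^{-1}+1$. These maps are
holomorphic and bounded on definite neighborhoods of the two corresponding
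arcs, and $F_\pm-R^mf$ is small on these arcs. Since $\eta\xi=\xi\eta$ and
$\phi\circ\tilde\xi=\phi-1$, the difference $F_+-R^mf$ remains small for a
definite distance beyond both ends of its arc. So the functions $F_\pm-\id$ on
$\R/\Z$ differ by a small amount on two overlaps of definite length. By the two
constants theorem, the same holds in complex neighborhoods of slightly shorter
intervals.

Patch these two functions with a partition of unity in $\operatorname{Re}z$.
The result is defined on a definite strip in $\mathbb{C}/\Z$, and its
$\bar\partial$-derivative is small. Subtracting the Cauchy transform of this
derivative, we obtain a real symmetric holomorphic map $F$ such that $F-\id$ is
periodic and bounded, and $F-F_\pm$ is small. In particular, the derivatives of
$F$ at $0$ of orders $1,\dots,\ell-1$ are small. We make them vanish by
subtracting a small trigonometric polynomial of degree at most $\ell$. By the
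maximum principle, $(F'-F_+')/z^{\ell-1}$ is now small near $0$. Hence
$F'(x)\asymp\sin^{\ell-1}\pi x$ on $\R$, for large $m$.

Finally, $F-C\lambda^m\le R^mf\le F+C\lambda^m$. By the monotonicity and
continuity of the rotation number, there is a small $t$ such that $F_m=F+t$ has
the rotation number of $R^mf$. The closure $\cK$ of the sequence $F_m$, on a
narrower strip, is a compact set of analytic critical circle maps. \qed

\subsection{Proof of Theorem \ref{smooth}}

Let $F_m$ and $G_m$ be the maps given by Lemma \ref{shadow} for $f$ and $g$.
They lie in one compact set of uniformly bounded type, and they have the same
rotation number. Let $H_m$ be their admissible conjugacy. By Lemma \ref{aneps},
\begin{equation}\label{one}
\epsilon_j(H_m)\le C\lambda^j .
\end{equation}

Let $H^f_m$ be the conjugacy from $R^mf$ to $F_m$ that fixes $0$. By Theorem
\ref{HS}, the iterates of $F_m$ are uniformly H\"older. Replacing one factor at
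a time, we get $\|(R^mf)^i-F_m^i\|_{C^0}\le Ci\lambda^{\gamma m}$. The first
$n$ points of the orbit of $0$ under $F_m$ are $Cn^{-\gamma}$-dense. Since
$H^f_m$ is monotone,
\[
\|H^f_m-\id\|_{C^0}\le Cn\lambda^{\gamma m}+Cn^{-\gamma}
\qquad\text{for every } n .
\]
For a suitable $n$, this is exponentially small in $m$. The interval $J_j$ of
$F_m$ is longer than $C^{-j}$. Hence, with a new $\lambda<1$,
\begin{equation}\label{two}
\epsilon_j(H^f_m)\le C^j\lambda^m ,
\end{equation}
and the same holds for $g$.

In the charts of Lemma \ref{shadow}, the conjugacy $h$ becomes
$(H^g_m)^{-1}\circ H_m\circ H^f_m$. The charts have bounded nonlinearity, so
their distortion on the intervals $J_{m+j}$ is at most $C\lambda^j$. By
\eqref{one} and \eqref{two},
\[
\epsilon_{m+j}(h)\le C\lambda^j+2C^j\lambda^m .
\]
Given $n$, take $j=[\vartheta n]$ and $m=n-j$, where $\vartheta>0$ is so small
that $C^\vartheta\lambda^{1-\vartheta}<1$. Then $\epsilon_n(h)$ tends to zero
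exponentially fast, and Lemma \ref{criterion} completes the proof. \qed

\bigskip

Theorem \ref{smooth} is less general than Theorems \ref{ac} and \ref{notlip}.
Its proof rests on the analytic theory, and we have not extended it to several
critical points or to other orders. All three theorems assume bounded type.
Proposition \ref{power} does not involve the combinatorics, but Lemma
\ref{transfer} does. For large partial quotients it would require a separate
estimate on intervals that contain many fundamental domains of an almost
parabolic return map. We do not know whether Theorem \ref{ac} holds for every
irrational rotation number.

\begin{thebibliography}{99}

\bibitem{AK} D. V. Anosov and A. B. Katok, New examples in smooth ergodic
theory. Ergodic diffeomorphisms, \emph{Trudy Moskov. Mat. Obshch.} 23 (1970).

\bibitem{Bo} F. Bonahon, The geometry of Teichm\"uller space via geodesic
currents, \emph{Invent. Math.} 92 (1988).

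\bibitem{Ca} L. Carleson, On mappings, conformal at the boundary,
\emph{J. Analyse Math.} 19 (1967).

\bibitem{Do} J. R. Dorronsoro, A characterization of potential spaces,
\emph{Proc. Amer. Math. Soc.} 95 (1985).

\bibitem{EF} G. Estevez and E. de Faria, Real bounds and quasisymmetric
rigidity of multicritical circle maps, \emph{Trans. Amer. Math. Soc.} 370
(2018); arXiv:1511.09056.

\bibitem{FM1} E. de Faria and W. de Melo, Rigidity of critical circle mappings
I, \emph{J. Eur. Math. Soc.} 1 (1999); arXiv:math/9711214.

\bibitem{FM2} E. de Faria and W. de Melo, Rigidity of critical circle mappings
II, \emph{J. Amer. Math. Soc.} 13 (2000).

\bibitem{GY1} I. Gorbovickis and M. Yampolsky, Rigidity, universality, and
hyperbolicity of renormalization for critical circle maps with non-integer
exponents, arXiv:1505.00686.

\bibitem{GY2} I. Gorbovickis and M. Yampolsky, Rigidity of analytic and smooth
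bi-cubic multicritical circle maps with bounded type rotation numbers,
arXiv:2112.05845.

\bibitem{GMM} P. Guarino, M. Martens and W. de Melo, Rigidity of critical
circle maps, \emph{Duke Math. J.} 167 (2018); arXiv:1511.02792.

\bibitem{GM} P. Guarino and W. de Melo, Rigidity of smooth critical circle
maps, \emph{J. Eur. Math. Soc.} 19 (2017).

\bibitem{KO} Y. Katznelson and D. Ornstein, The absolute continuity of the
conjugation of certain diffeomorphisms of the circle, \emph{Ergodic Theory
Dynam. Systems} 9 (1989).

\bibitem{KT} K. Khanin and A. Teplinsky, Robust rigidity for circle
diffeomorphisms with singularities, \emph{Invent. Math.} 169 (2007).

\bibitem{KY} D. Khmelev and M. Yampolsky, The rigidity problem for analytic
critical circle maps, \emph{Mosc. Math. J.} 6 (2006).

\bibitem{La} O. E. Lanford, Renormalization group methods for circle mappings,
in \emph{Nonlinear Evolution and Chaotic Phenomena}, Plenum, 1988.

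\bibitem{LKK} K. de Leeuw, J.-P. Kahane and Y. Katznelson, Sur les coefficients
de Fourier des fonctions continues, \emph{C. R. Acad. Sci. Paris} 285 (1977).

\bibitem{LW} J. Li and L. Wang, On $C^2$ circle diffeomorphisms with rotation
numbers of constant type, arXiv:2610.30750.

\bibitem{MP} W. de Melo and A. A. Pinto, Rigidity of $C^2$ infinitely
renormalizable unimodal maps, \emph{Comm. Math. Phys.} 208 (1999).

\bibitem{MY} T. Mesikepp and Y. Yang, On Loewner energy and curve composition,
arXiv:2505.03630.

\bibitem{Na} A. Navas, Actions de groupes de Kazhdan sur le cercle,
\emph{Ann. Sci. \'Ecole Norm. Sup.} 35 (2002).

\bibitem{Pe} C. L. Petersen, The Herman--\'Swi\c{a}tek theorem with
applications, in \emph{The Mandelbrot Set, Theme and Variations}, Cambridge
Univ. Press, 2000.

\bibitem{Su} D. Sullivan, Bounds, quadratic differentials, and renormalization
conjectures, in \emph{AMS Centennial Publications}, vol. II, 1992.

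\bibitem{Sw} G. \'Swi\c{a}tek, On critical circle homeomorphisms,
\emph{Bol. Soc. Brasil. Mat.} 29 (1998).

\bibitem{Yo} J.-C. Yoccoz, Il n'y a pas de contre-exemple de Denjoy analytique,
\emph{C. R. Acad. Sci. Paris} 298 (1984).

\end{thebibliography}

\end{document}
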